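\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{mydef}[mythm]{Definition}
\newtheorem{myex}[mythm]{Example}
\newtheorem{mycor}[mythm]{Corollary}
\newtheorem{mylem}[mythm]{Lemma}

\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator*{\avg}{avg}
\def\norm#1{\left\|#1\right\|}

\title{The Ball Multiplier Problem over Non-Archimedean Local Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the semialgebraic subsets of a $p$-adic vector space whose indicator functions are Fourier multipliers on a Lebesgue space with exponent in $(1,\infty)\setminus\{2\}$. They are the sets that can be described by the valuations and leading digits of finitely many affine functions. The same criterion holds for multiplicative characters of polynomials. Over non-archimedean local fields of any characteristic, we also characterize the analytic hypersurfaces that give bounded Fourier multipliers, and the transverse ones that give bounded Schur multipliers. In particular, the theorems of \cite{F71} and \cite{PST25} have counterparts over these fields. The proofs use Kakeya-type sets.
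\end{abstract}

\section{Introduction and Background}

A bounded function $m$ is called an \emph{$L^p$ multiplier} if the operator $f\mapsto(m\widehat f)^{\vee}$ is bounded on $L^p$. Fefferman proves in \cite{F71} that the indicator function of the ball in $\mathbb R^n$ is not an $L^p$ multiplier when $n\geq2$ and $p\neq2$. His proof has two parts. A lemma of Meyer turns a bound for the ball into a vector-valued bound for its tangent half-spaces, and a Kakeya set shows that this bound is false. Estimates of Fefferman \cite{F73} and C\'ordoba \cite{C77} show that the failure is only logarithmic in the plane for $4/3\leq p\leq4$.

Parcet, de la Salle and Tablate extend Fefferman's theorem to Schur multipliers in \cite{PST25}. They consider a domain with transverse $C^1$ boundary in a product of two real manifolds. Its indicator function is locally a Schur multiplier of the Schatten class $S_p$, for $1<p<\infty$ and $p\neq2$, exactly when the domain locally has the form $\{f_1(x)>f_2(y)\}$.

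Much of the surrounding theory is available over a non-archimedean local field $K$. Taibleson \cite{T75} develops singular integrals and Littlewood--Paley theory. Hickman and Wright \cite{HW18} study the restriction problem, and Arsovski \cite{A24} and Salvatore \cite{S23} prove that Kakeya sets have full dimension. Lafforgue and de la Salle \cite{LS11} find obstructions to the boundedness of Schur multipliers over $K$, but in a fixed dimension these apply only when $p$ is far enough from $2$.

A metric ball in $K^n$ is a coset of an open subgroup, so it is a multiplier for every $p$. However, the symbol of the Euclidean ball is $\frac12(1+\operatorname{sgn}(1-|\xi|^2))$, and $\operatorname{sgn}$ is a character of $\mathbb R^\times$. The ball multiplier problem over $K$ therefore concerns symbols $\chi(P(\xi))$, where $P$ is a polynomial and $\chi$ is a unitary character of $K^\times$. More generally, one can ask which semialgebraic sets are multipliers. We know of no earlier solution for $p$ close to $2$, even when $P$ is quadratic.

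Looking at tangent hyperplanes does not suffice to answer this question. A polynomial with no zeros can give an unbounded multiplier. In positive characteristic, so can a curve whose tangent lines are all horizontal. Both examples appear in Section 7.

Let $R$ be the ring of integers of $K$ and let $\pi$ be a uniformizer. Given non-constant affine functions $L_1,\ldots,L_s$ on $K^n$ and an integer $N\geq1$, a \emph{cell} is a nonempty set of the form
\[\{\xi: L_j(\xi)\in u_j(1+\pi^NR)\text{ for }1\leq j\leq s\},\qquad u_j\in K^\times.\]
We call a function \emph{polyhedral} if, for some choice of the $L_j$ and $N$, it is a.e.\ constant on each cell. Our main theorem concerns the \emph{algebraic symbols} of Definition \ref{Algebraic}. These include the indicator functions of all semialgebraic sets and all of the functions $\chi(P)$.

\begin{mythm}\label{Main}
Let $K$ be a non-archimedean local field of characteristic zero, and let $m$ be an algebraic symbol on $K^n$. Let $1<p<\infty$ and $p\neq2$. Then $m$ is an $L^p$ multiplier if and only if $m$ is polyhedral.
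\end{mythm}

The next two theorems hold in every characteristic, for the same range of $p$. In both, $\phi$ is either a nontrivial unitary character of $K^\times$ or the function $\one_R$, and $\phi_N(x)=\phi(\pi^{-N}x)$. We write $\norm{\cdot}_{M_p}$ and $\norm{\cdot}_{MS_p}$ for the Fourier and Schur multiplier norms.

\begin{mythm}\label{Fourier}
Let $F$ be a $K$-valued analytic function near $\xi_0\in K^n$, with $F(\xi_0)=0$ and $\nabla F(\xi_0)\neq0$.
\begin{enumerate}
\item[(a)] Suppose that the zeros of $F$ in some ball about $\xi_0$ form a coset of an additive subgroup. Then $\sup_N\norm{\one_B\,\phi_N(F)}_{M_p}<\infty$ for all small balls $B$ about $\xi_0$.
\item[(b)] Otherwise, for every ball $B$ about $\xi_0$ on which $F$ is defined, there is $c_B>0$ such that for all large $N$,
\[\norm{\one_B\,\phi_N(F)}_{M_p}\geq c_BN^{|1/2-1/p|}.\]
\end{enumerate}
\end{mythm}

\begin{mythm}\label{Schur}
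Let $F$ be a $K$-valued analytic function near $(x_0,y_0)\in K^n\times K^{n'}$. Suppose that $F=0$, $\nabla_xF\neq0$ and $\nabla_yF\neq0$ at this point.
\begin{enumerate}
\item[(a)] Suppose that near $(x_0,y_0)$ the zero set of $F$ is $\{f_1(x)=f_2(y)\}$ for $K$-valued analytic submersions $f_1,f_2$. Then $\sup_N\norm{\one_B\,\phi_N(F)}_{MS_p}<\infty$ for all small balls $B$ about $(x_0,y_0)$.
\item[(b)] Otherwise, the lower bound of Theorem \ref{Fourier}(b) holds for $\norm{\one_B\,\phi_N(F)}_{MS_p}$.
\end{enumerate}
\end{mythm}

When $\phi$ is a character, these norms do not depend on $N$, so part (b) says that they are infinite. When $\phi=\one_R$, the exponent in Theorem \ref{Fourier}(b) cannot be improved for $4/3\leq p\leq4$; see Example \ref{Sharp}.

\section{Preliminaries}

Let $q$ be the number of elements of $R/\pi R$, so that $|\pi|=q^{-1}$. We give $K^n$ the maximum norm and the Haar measure with $|R^n|=1$. Fix an additive character $\psi$ of $K$ that is trivial on $R$ but not on $\pi^{-1}R$, and put $\widehat f(\xi)=\int f(x)\psi(-x\cdot\xi)\,dx$. If $\Theta\subset K^n$ is a compact open subgroup, then so is its annihilator $\Theta^\perp$, and $|\Theta||\Theta^\perp|=1$. The multiplier $\one_\Theta$ averages over cosets of $\Theta^\perp$, so it has norm $1$.

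The norm $\norm{m}_{M_p}$ is unchanged when $m$ is composed with a translation or a bicontinuous additive automorphism of $K^n$. A bound on this norm passes to bounded a.e.\ limits. Both multiplier norms are the same for $p$ and its conjugate exponent $p'$, so \emph{we assume $p>2$ in the proofs of the theorems}. If the operators $S_j$ have symbols that are translates of $m$, then
\begin{equation}\label{Meyer}
\Big\|\Big(\sum|S_jf_j|^2\Big)^{1/2}\Big\|_p\leq\norm{m}_{M_p}\Big\|\Big(\sum|f_j|^2\Big)^{1/2}\Big\|_p.
\end{equation}
This is the Marcinkiewicz--Zygmund inequality applied to modulations of the $f_j$, as in Meyer's lemma \cite{F71}.

For a function $m(x,y)$ on a product of measure spaces, $\norm{m}_{MS_p}$ is the norm on $S_p$ of the map that multiplies the kernel of an operator by $m$. We use the following fact from \cite[Lemma 1.1]{PST25}, which is based on \cite{LS11}.

\begin{mylem}\label{Pullback}
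Let $f_1:X\to X'$ and $f_2:Y\to Y'$ be measurable maps between atomless $\sigma$-finite measure spaces, under which preimages of null sets are null. Then $\norm{m(f_1(x),f_2(y))}_{MS_p}\leq\norm{m}_{MS_p}$ for every $m\in L^\infty(X'\times Y')$.
\end{mylem}

Suppose that finitely many functions $\widehat f_j$ are supported in a compact open subgroup $H$. Let $A((j,\theta'),\theta)=\widehat f_j(\theta'-\theta)$ for $\theta,\theta'\in H$. The characters of $H$ diagonalize $A^*A$, and the eigenvalues are $\sum_j|f_j(x)|^2$ for $x\in K^n/H^\perp$. Hence
\begin{equation}\label{Schatten}
\norm{A}_{S_p}=|H|^{1/p}\Big\|\Big(\sum|f_j|^2\Big)^{1/2}\Big\|_p.
\end{equation}
In particular, $\norm{\one_Hm}_{M_p}$ is at most the Schur norm of $m(x-y)$ on $H\times H$.

The boundedness assertions in our three theorems come from the next lemma. Its Fourier part is classical \cite{T75}.

\begin{mylem}\label{OneVariable}
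Let $\omega$ be a bounded function on $K^\times$ that is invariant under $1+\pi^cR$, where $c\geq1$. Then $\norm{\omega}_{M_p}\leq C\norm{\omega}_\infty$, where $C$ depends only on $p,q,c$. The same bound holds for the Schur norm of $\omega(x-y)$ on $B\times B$, for every ball $B$.
\end{mylem}
\begin{proof}
By (\ref{Schatten}) and a limit over increasing balls, we need only prove the second assertion. After rescaling we may take $B=R$. Expand $x$ and $y$ in base $\pi$, and let $j$ be the first position at which their digits differ. Then $\omega(x-y)$ is determined by $j$ and by the blocks $\alpha,\beta$ of $c$ digits of $x,y$ that start at position $j$. There are finitely many choices of $\alpha$, $\beta$ and $j\bmod c$, so we fix them. By convexity, it suffices to bound the indicator function of the set $E$ of such pairs for which $j$ lies in a prescribed set $\mathcal J$.

Cut each expansion into an initial block of length $j\bmod c$, followed by blocks of length $c$. Order the blocks so that $\alpha$ immediately precedes $\beta$, and let $<$ be the resulting lexicographic order on $R$. Define $<'$ in the same way, but exchange $\alpha$ and $\beta$ at the positions in $\mathcal J$. Then $E=\{x<y\}\cap\{y<'x\}$. Up to null sets, each order is the pullback of the order on $[0,1]$ by a measure-preserving map. Triangular truncation is bounded on $S_p$ \cite{GK70}, so Lemma \ref{Pullback} completes the proof.
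\end{proof}

A function is \emph{analytic} if it is locally the sum of a convergent power series. The inverse and implicit function theorems hold for such functions in every characteristic \cite{S92}. Two analytic submersions to $K$ with the same zero set differ locally by a nonvanishing analytic factor, as one sees by taking one of them as a coordinate.

For the rest of this section, $K$ has characteristic zero. A subset of $K^n$ is \emph{semialgebraic} if it is a finite Boolean combination of sets $\{\xi:P(\xi)\text{ is a }\nu\text{th power}\}$, with $P$ a polynomial and $\nu\geq1$. Conditions $|P|\leq|Q|$ on polynomials are semialgebraic \cite{D84}. We need the curve selection lemma of \cite{SD88,DD88}, which is stated for general $p$-adic fields in \cite{CCL12}.

\begin{mylem}\label{Selection}
Let $\Sigma\subset K^n$ be semialgebraic and let $x$ lie in its closure. There is a map $R\to K^n$, given by convergent power series, that sends $0$ to $x$ and $R\setminus\{0\}$ into $\Sigma$.
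\end{mylem}

Products and powers of vectors will be taken coordinatewise.

\begin{mydef}\label{Algebraic}
An algebraic symbol is a function equal a.e.\ to $\Omega(P_1,\ldots,P_r)$, where the $P_i$ are nonzero polynomials and $\Omega:(K^\times)^r\to\mathbb C$ satisfies
\begin{equation}\label{Homogeneous}
\Omega(\lambda^\nu x)=\chi(\lambda)\Omega(x)\qquad(\lambda,x\in(K^\times)^r)
\end{equation}
for some integer $\nu\geq1$ and some continuous unitary character $\chi$ of $(K^\times)^r$.
\end{mydef}

The $\nu$th power map on $K^\times$ is open, and its image has finite index. Therefore $\Omega$ is bounded, and it is invariant under $(1+\pi^cR)^r$ for some $c\geq1$.

\section{Construction of Kakeya-Type Sets}

Fefferman's argument uses disjoint tubes that overlap heavily after each is translated along its axis. Our tubes will be cosets of compact open subgroups, and it is convenient to describe them on the frequency side.

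\begin{mydef}\label{Tree}
A tree of characters of depth $D$ in $K^n$ consists of a compact open subgroup $\Theta_w$ for each binary word $w$ of length at most $D$, and a character $\lambda_\eps(\xi)=\psi(t_\eps\cdot\xi)$ for each word $\eps$ of length $D$. Whenever $w$ is a proper prefix of $\eps$ and $\eps'$, we require that $\Theta_w\subset\Theta_\eps$, and that $\lambda_\eps$ and $\lambda_{\eps'}$ agree on $\Theta_w$ if and only if the letter following $w$ is the same in $\eps$ and $\eps'$.
\end{mydef}

The next proof adapts the percolation argument of Bateman and Katz \cite{BK08}. Random Kakeya sets over local fields are also studied by Caruso \cite{C18}.

\begin{mylem}\label{Kakeya}
Given a tree of characters of depth $D$, there is a ball $X$ and a finite partition $\mathcal T$ of $X$ with the following properties. Each $T\in\mathcal T$ is a coset of $\Theta_\eps^\perp$ for some $\eps=\eps(T)$, and the translates $T'=T+t_{\eps(T)}$ satisfy $|\bigcup T'|\leq4|X|/D$.
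\end{mylem}
\begin{proof}
Let $X$ be a ball about $0$ that contains every $\Theta_w^\perp$ and every $t_\eps$. For each word $w$ of length less than $D$, choose a function $\beta_w:X/\Theta_w^\perp\to\{0,1\}$, taking all of the values of all of these functions to be independent fair bits. Define
\[X_\eps=\{x\in X:\beta_{\eps_1\cdots\eps_{i-1}}(x)=\eps_i\text{ for }1\leq i\leq D\}.\]
These sets partition $X$. Since $\Theta_\eps^\perp\subset\Theta_w^\perp$ for each prefix $w$ of $\eps$, the set $X_\eps$ is a union of cosets of $\Theta_\eps^\perp$. These cosets form $\mathcal T$.

Fix $x\in X$. By Definition \ref{Tree}, the coset $x-t_\eps+\Theta_w^\perp$ depends only on $w$ and the letter that follows $w$ in $\eps$, and the two letters give different cosets. Call the corresponding edge of the binary tree open if the value of $\beta_w$ on this coset is that letter. The edges are open independently with probability $1/2$. Moreover, $x\in\bigcup(X_\eps+t_\eps)$ exactly when an open path joins the root to a leaf.

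The probability $u_D$ of this event satisfies $u_0=1$ and $u_{D+1}=u_D-u_D^2/4$. Thus $1/u_{D+1}\geq1/u_D+1/4$, and $u_D\leq4/D$. Integrating in $x$ shows that some choice of the $\beta_w$ works.
\end{proof}

For $T\in\mathcal T$ and $\eps=\eps(T)$, we have
\begin{equation}\label{Product}
\widehat{\one_T}\,\overline{\widehat{\one_{T'}}}=|T|\,|\Theta_\eps|^{-1}\one_{\Theta_\eps}\lambda_\eps.
\end{equation}
The function $\sum\one_{T'}$ has integral $|X|$ and is supported on a set of measure at most $4|X|/D$. Since $p'<2$, H\"older's inequality gives
\begin{equation}\label{Gain}
\Big\|\Big(\sum\one_T\Big)^{1/2}\Big\|_p\Big\|\Big(\sum\one_{T'}\Big)^{1/2}\Big\|_{p'}\leq|X|(4/D)^{1/2-1/p}.
\end{equation}

\begin{mycor}\label{Lower}
Suppose that for some tree of characters of depth $D$ and some points $\xi_\eps$, we have
\[\Big|\avg_{\xi\in\Theta_\eps}m(\xi_\eps+\xi)\lambda_\eps(\xi)\Big|\geq\gamma\quad\text{for every }\eps.\]
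Then $\norm{m}_{M_p}\geq\gamma(D/4)^{1/2-1/p}$.
\end{mycor}
\begin{proof}
Let $S_T$ have symbol $m(\xi_{\eps(T)}+\cdot)$. By (\ref{Product}), $\sum|\langle S_T\one_T,\one_{T'}\rangle|\geq\gamma|X|$. Bound this sum from above by the Cauchy--Schwarz and H\"older inequalities, followed by (\ref{Meyer}) and (\ref{Gain}).
\end{proof}

\section{Proof of Theorem \ref{Main}}

We start with the easier implication, which holds in every characteristic.

\begin{mylem}\label{Polyhedral}
Every bounded polyhedral function is an $L^p$ multiplier.
\end{mylem}
\begin{proof}
For a cell $C$, let $S_C$ have symbol $\one_C$. Let $\omega_1,\ldots,\omega_s$ be functions on $K^\times/(1+\pi^NR)$ whose values are independent random signs. By Lemma \ref{OneVariable}, each $S_C$ is bounded, and the multipliers $\prod_j\omega_j(L_j)$ are uniformly bounded. Each of the latter is its own inverse. Applying Khintchine's inequality $s$ times, we get
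\[\norm{f}_p\approx\Big\|\Big(\sum_C|S_Cf|^2\Big)^{1/2}\Big\|_p\qquad(f\in L^2\cap L^p).\]
Hence the finite sums $\sum c_CS_C$ with $|c_C|\leq1$ are uniformly bounded. The lemma follows on taking an a.e.\ limit.
\end{proof}

For the rest of the section, $K$ has characteristic zero. The plan for the converse is as follows. A symbol that is not polyhedral must vary on very small boxes along some curve. Rescaling along this curve produces limits that are invariant under a unipotent flow. Kakeya-type sets show that a multiplier with this invariance does not depend on the variables moved by the flow. We then stretch the boxes in these variables, one after another, until the limit has to be constant.

For $1\leq k\leq n$, consider the vector field
\[Y_k=\partial_{y_1}+y_1\partial_{y_2}+\cdots+y_{k-1}\partial_{y_k}.\]
Its flow $\Phi_s$ fixes $y_j$ for $j>k$. For $j\leq k$ it replaces $y_j$ by $\sum_{i=0}^jy_{j-i}s^i/i!$, where $y_0=1$. A polynomial annihilated by $Y_k$ is invariant under this flow.

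\begin{mylem}\label{Flow}
Let $m$ be an $L^p$ multiplier such that $m\circ\Phi_s=m$ a.e.\ for every $s\in K$. Then $m$ is a.e.\ independent of $y_1,\ldots,y_k$.
\end{mylem}
\begin{proof}
For $k=1$ the flow is translation in $y_1$. For $k\geq2$ it suffices to show that $m$ is independent of $y_k$. Indeed, $m$ is then invariant under the flow of $Y_{k-1}$, and we can use induction.

Suppose instead that $m(\cdot+ze_k)\neq m$ on a set of positive measure. Choose a ball $\Theta$ about $0$, of radius $\varrho$, that contains $ze_k$ and a positive measure part of this set. Expanding $m$ in a Fourier series on $\Theta$, we find $t\in K^n$ with
\[\psi(t_kz)\neq1,\qquad\gamma:=\Big|\avg_{y\in\Theta}m(y)\psi(t\cdot y)\Big|>0.\]
Write $\varrho\norm{t}=q^M$, and note that $M\geq1$. The linear part of $\Phi_s$ is $U_s=\exp(sG)$, where $Ge_j=e_{j+1}$ for $j<k$ and $Ge_j=0$ for $j\geq k$.

Given $D$, let $\sigma_i=\pi^{-M(D+1-i)}$, and put $s_w=\sum_iw_i\sigma_i$ for each word $w$. For $\eps$ of length $D$ and $w$ of length $i-1<D$, define
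\[\Theta_\eps=U_{s_\eps}\Theta,\qquad\lambda_\eps(y)=\psi(t\cdot U_{-s_\eps}y),\qquad\Theta_w=U_{s_w}\Theta^{(i)},\]
where
\[\Theta^{(i)}=\{y:\sigma_i^jG^jy/j!\in\Theta\text{ for }0\leq j<k\}.\]

We check that this is a tree of characters. If $\eps$ extends $w$, then $s_\eps=s_w+\sigma$ with $|\sigma-\eps_i\sigma_i|\leq q^{-M}|\sigma_i|$. For $y\in\Theta^{(i)}$, the vector $U_{-\sigma}y$ is a polynomial in $\sigma/\sigma_i$ with coefficients in $\Theta$. It follows that $\Theta_w\subset\Theta_\eps$, and that
\[\lambda_\eps(U_{s_w}y)=\psi(t\cdot U_{-\eps_i\sigma_i}y)\qquad(y\in\Theta^{(i)}).\]
So the restriction of $\lambda_\eps$ to $\Theta_w$ depends only on $\eps_i$. To separate the two values of $\eps_i$, take $y=z(k-1)!(-\sigma_i)^{1-k}e_1\in\Theta^{(i)}$. Then $U_{-\sigma_i}y-y$ differs from $ze_k$ by a vector of norm at most $\varrho/|\sigma_i|\leq1/\norm{t}$. The ratio of the two characters at this point is therefore $\psi(t_kz)\neq1$.

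Finally, $m(\Phi_s(0)+U_sy)=m(y)$ a.e. Corollary \ref{Lower}, with $\xi_\eps=\Phi_{s_\eps}(0)$, gives $\norm{m}_{M_p}\geq\gamma(D/4)^{1/2-1/p}$ for every $D$. This is a contradiction.
\end{proof}

Fix a system of affine coordinates on $K^n$. For $\xi\in(K^\times)^n$ and $0<|\rho|<1$, define the \emph{box}
\[B(\xi,\rho)=\{\xi(1+\rho\eta):\eta\in R^n\}.\]
Each box is a disjoint union of $q^n$ \emph{children} of the form $B(\xi',\pi\rho)$. Let $W_N$ be the set of $\xi\in(K^\times)^n$ for which any two of the numbers $1,|\xi_1|,\ldots,|\xi_n|$ differ by a factor of at least $q^N$.

\begin{mylem}\label{Boxes}
Let $m=\Omega(P_1,\ldots,P_r)$ be an algebraic symbol that is an $L^p$ multiplier. In each system of affine coordinates, there is an $N$ such that $m$ is a.e.\ constant on $B(\xi,\pi^N)$ for every $\xi\in W_N$.
\end{mylem}
\begin{proof}
Suppose that there is no such $N$.

\emph{Step 1: Stable points.} For $B=B(\xi,\rho)$, let $\norm{P}_B$ be the largest absolute value of a coefficient of $\eta\mapsto P(\xi(1+\rho\eta))$. This depends only on $P$ and $B$. Call $x\in B$ \emph{stable in $B$} if $|P_i(x)|\geq\delta\norm{P_i}_B$ for all $i$. The polynomials of bounded degree and coefficient norm $1$ form a compact set, and each has a null zero set. We may therefore fix $\delta>0$ so that the unstable points of any box have relative measure at most $q^{-n}/3$. A box and any of its children then have a stable point in common.

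Suppose that for every box $B'\subset B$, the function $m$ is constant on the points stable in $B'$. These constants agree for parent and child, so they are all equal. Every point at which no $P_i$ vanishes is stable in all small boxes containing it. Thus $m$ is a.e.\ constant on $B$.

Our assumption therefore gives, for every $N$, a box $B(\xi,\rho)$ with $\xi\in W_N$ and $|\rho|\leq q^{-N}$, and vectors $\eta,\eta'\in R^n$, such that
\begin{equation}\label{Witness}
\begin{gathered}
x=\xi(1+\rho\eta)\text{ and }x'=\xi(1+\rho\eta')\text{ are stable in }B(\xi,\rho),\\
\text{and }m(x)\neq m(x').
\end{gathered}
\end{equation}

\emph{Step 2: A curve of boxes.} Pass to a subsequence along which $\eta$ and $\eta'$ converge and the order of $1,|\xi_1|,\ldots,|\xi_n|$ is fixed. List $1,\xi_1,\ldots,\xi_n$ by decreasing absolute value, and let $z_1,\ldots,z_n$ be the ratios of each term to the preceding one. Then $z\to0$, and each $\xi_i$ is a fixed Laurent monomial in $z$.

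The set of $(z,\rho,\eta,\eta')$ satisfying (\ref{Witness}) is semialgebraic. Indeed, stability is a condition on absolute values of rational functions, and it implies $\delta\leq|P_i(x')/P_i(x)|\leq1/\delta$. By (\ref{Homogeneous}), whether $m(x)\neq m(x')$ is determined by the classes of the $P_i(x)$ modulo $\nu$th powers and of the ratios $P_i(x')/P_i(x)$ modulo $1+\pi^cR$. Only finitely many classes occur.

Lemma \ref{Selection} now gives Laurent series $\xi_i(\tau)$ and power series $\rho(\tau),\eta(\tau),\eta'(\tau)$ that satisfy (\ref{Witness}) for all small $\tau\neq0$. Let $b\geq1$ be the order of $\rho$, and let $d_i$ be the order of $\xi_i$. Every $z_i(\tau)$ has positive order, so the integers $0,d_1,\ldots,d_n$ are distinct.

Write $\partial=\tau\,d/d\tau$. The matrix $V(\tau)=(\partial^j\xi_i/\xi_i)_{1\leq i,j\leq n}$ has power series entries, and $V(0)=(d_i^{\,j})$ is invertible by the Vandermonde formula. So $\partial\xi,\ldots,\partial^n\xi$ is a basis of $K^n$ for small $\tau\neq0$. Also $\partial^{n+1}\xi=\sum_j\beta_j(\tau)\partial^j\xi$ for some power series $\beta_j$.

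\emph{Step 3: Limits along the curve.} Define
\[\mathcal P_i(\tau,y)=P_i\Big(\xi(\tau)+\sum_{j=1}^ny_j\partial^j\xi(\tau)\Big).\]
This is a nonzero polynomial in $y$ whose coefficients are Laurent series in $\tau$. For $a\in[b/n,b]$, give $\tau$ the weight $1$ and give $y_j$ the weight $a_j=\min(ja,b)$. Let $P_{i,a}(y)$ be the sum of the terms of $\mathcal P_i$ of least weight, evaluated at $\tau=1$. It is a nonzero polynomial. Put
\[m_a=\Omega(P_{1,a},\ldots,P_{r,a}).\]

Suppose that $a$ is rational. Choose a positive integer $Q$ such that $Q$ and all of the $Qa_j$ are multiples of $\nu$. For small $\sigma\neq0$, set $\tau=\sigma^Q$ and consider the invertible affine map $g_\sigma(y)=\xi+\sum_j\sigma^{Qa_j}y_j\partial^j\xi$. There are integers $\mu_i$ such that
\begin{equation}\label{Limit}
P_i(g_\sigma(y))=\sigma^{\nu\mu_i}\big(P_{i,a}(y)+O(\sigma)\big).
\end{equation}
By (\ref{Homogeneous}), unimodular multiples of $m\circ g_\sigma$ converge a.e.\ to $m_a$. Hence $m_a$ is an $L^p$ multiplier.

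We claim that $m_b$ is not a.e.\ constant. When $a=b$ we have
\[\xi(1+\rho\eta)=g_\sigma(A(\tau)\eta),\qquad A(\tau)=\tau^{-b}\rho(\tau)V(\tau)^{-1},\]
and $A(0)$ is invertible. By (\ref{Limit}), the numbers $|\sigma|^{-\nu\mu_i}\norm{P_i}_{B(\xi,\rho)}$ are bounded away from zero. Stability then shows that no $P_{i,b}$ vanishes at $A(0)\eta(0)$ or at $A(0)\eta'(0)$. So $m_b$ is constant near each of these two points. By (\ref{Witness}) and (\ref{Limit}), the two values are different.

\emph{Step 4: Invariance.} The chain rule gives
\[\partial\mathcal P_i=\Big(\partial_{y_1}+\sum_{j<n}y_j\partial_{y_{j+1}}+y_n\sum_j\beta_j\partial_{y_j}\Big)\mathcal P_i.\]
The operators $\partial$ and $y_n\beta_j\partial_{y_j}$ do not lower weights. The operator $\partial_{y_1}$ lowers them by $a$. The operator $y_j\partial_{y_{j+1}}$ lowers them by $a$ if $(j+1)a\leq b$, and by less than $a$ otherwise. Put $k(a)=\lfloor b/a\rfloor$. Comparing the terms whose weight is $a$ less than the least weight in $\mathcal P_i$, we get
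\[Y_{k(a)}P_{i,a}=0.\]
By Lemma \ref{Flow}, $m_a$ is a.e.\ independent of $y_1,\ldots,y_{k(a)}$ for every rational $a$. In particular, $m_{b/n}$ is a.e.\ constant.

\emph{Step 5: Comparing the limits.} Only the leading term of each coefficient of $\mathcal P_i$ can have least weight. The weights of these finitely many terms are piecewise affine functions of $a$ with rational coefficients. We can therefore cut $[b/n,b]$ at finitely many rational points, including the points $b/j$, so that the terms of least weight do not change within any of the resulting open intervals.

Let $a'$ be a rational point of one of these intervals, and let $a$ be either endpoint. Then $k(a')\leq k(a)$, and $a_j'=a_j=b$ for $j>k(a')$. By continuity, the terms of least weight for $a'$ are among those for $a$. So $P_{i,a'}$ consists of those terms $y^\alpha$ of $P_{i,a}$ that minimize $\sum_j(a_j'-a_j)\alpha_j$.

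Let $\Delta_\sigma$ multiply each $y_j$ by $\sigma^{Q(a_j'-a_j)}$, where $Q$ is sufficiently divisible. As in Step 3, unimodular multiples of $m_a\circ\Delta_\sigma$ converge a.e.\ to $m_{a'}$. But $\Delta_\sigma$ moves only variables on which $m_a$ does not depend. Hence $m_{a'}$ is a.e.\ a unimodular multiple of $m_a$.

Passing through the intervals in turn, we find that $m_b$ is a.e.\ a multiple of $m_{b/n}$. This contradicts Steps 3 and 4.
\end{proof}

It remains to show that finitely many coordinate systems suffice.

\begin{mylem}\label{Cover}
To each ordered basis $\mathcal L=(L_0,\ldots,L_n)$ of the linear forms on $K^{n+1}$, assign a number $\delta_{\mathcal L}>0$. Then $K^{n+1}$ is covered by finitely many of the sets
\[W(\mathcal L)=\{x:|L_j(x)|\leq\delta_{\mathcal L}|L_{j-1}(x)|\text{ for }1\leq j\leq n\}.\]
\end{mylem}
\begin{proof}
We use induction, the case $n=0$ being trivial. Given $x_0\neq0$, fix $L_0$ with $L_0(x_0)\neq0$. Apply the induction hypothesis to $K^{n+1}/Kx_0$, assigning $\delta_{(L_0,L_1,\ldots,L_n)}$ to the basis $(L_1,\ldots,L_n)$. This gives finitely many bases such that every point satisfies the inequalities with $j\geq2$ for one of them. Since $L_1(x_0)=0$, the inequality with $j=1$ holds near $x_0$ for all of them. The lemma follows from homogeneity and the compactness of the unit sphere.
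\end{proof}

Now let $m$ be an algebraic symbol that is an $L^p$ multiplier. Identify affine functions on $K^n$ with linear forms on $K^{n+1}$. Given a basis $\mathcal L$, write the constant function as $1=\sum c_jL_j$, and let $j_0$ be the least index with $c_{j_0}\neq0$. The $L_j$ with $j\neq j_0$ are affine coordinates on $K^n$. Let $N$ be the integer that Lemma \ref{Boxes} provides in these coordinates.

If $\delta_{\mathcal L}$ is small enough, then $|c_{j_0}L_{j_0}|=1$ at all points of $K^n$ in $W(\mathcal L)$. Decreasing $\delta_{\mathcal L}$ further, we ensure that each such point lies in $W_N$, unless some $L_j$ vanishes there.

Take the finitely many bases given by Lemma \ref{Cover}. Form cells using all of their non-constant members and the largest of their integers $N$. Each cell lies in a box on which $m$ is a.e.\ constant. Thus $m$ is polyhedral, and Theorem \ref{Main} is proved.

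\section{Proof of Theorem \ref{Fourier}}

From now on the characteristic of $K$ is arbitrary. Fix $c\geq1$ so that $\phi$ is invariant under $1+\pi^cR$. Call an integer $k\geq1$ \emph{additive} if $(s+s')^k=s^k+s'^k$ identically in $K$. This means that $k$ is $1$, or is a power of the characteristic when that is positive.

We will twice use the following observation. Suppose that a power series depends on a variable $v_1$, and let $k$ be the largest additive integer such that it is a series in $v_1^k$. Then its derivative with respect to the variable $v_1^k$ is a nonzero series.

\begin{mylem}\label{Slopes}
Let $k$ be additive, and let $a(v)$ be a non-constant power series converging on a ball $V$. For every sufficiently large integer $r$, there are $\Gamma\neq0$ and $h\geq1$ with the following property. For every $D$ there are points $v_\eps\in V$ and a tree of characters of depth $D$ in $K^2$ such that, with $a_\eps=a(v_\eps)$,
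\[\Theta_\eps=\{(\eta,s):|\eta-a_\eps s^k|\leq1,\ |s|\leq q^{hD}\},\]
and such that for every measurable function $E:\Theta_\eps\to K$,
\begin{equation}\label{Average}
\Big|\avg_{\Theta_\eps}\phi_r(\eta-a_\eps s^k+E)\,\lambda_\eps-\Gamma\Big|\leq2q^c\sup|E|.
\end{equation}
\end{mylem}
\begin{proof}
We may suppose that $a$ depends on the first coordinate. By the observation above, there are an additive $k'$, a point $v^0\in V$ and $b_0\neq0$ such that
\[a(v^0+\sigma e_1)-a(v^0+\sigma'e_1)=(\sigma-\sigma')^{k'}(b_0+o(1))\quad\text{as }\sigma,\sigma'\to0.\]
Fix $j\geq0$ so that $b=\pi^{jk'}b_0$ lies in $R$.

Let $\Gamma_r(t)=\int_R\phi_r(\eta)\psi(t\eta)\,d\eta$. A change of variables shows that $|\Gamma_r(t)|$ depends only on $|t|$. If $\Gamma_r$ vanished whenever $|tb|>1$, then $\phi$ would be a.e.\ constant on $\pi^{-r}bR$, which is false for large $r$. So $\Gamma_r$ is nonzero on some sphere on which $|tb|>1$. This sphere generates the ball of the same radius as an additive group. It therefore contains a point $t$ with $\psi(tb)\neq1$. Put $\Gamma=\Gamma_r(t)$.

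For a large integer $M$, set $h=k'M$ and $v_\eps=v^0+\pi^j\sum_{i=1}^D\eps_i\pi^{kMi}e_1$. We can choose $M$, independently of $D$, so that $v_\eps\in V$, $q^{kh}\geq|t|$, and
\[|a_\eps-a_{\eps'}-(\eps_i-\eps_i')\pi^{khi}b|\leq q^{-khi}/|t|\]
whenever $\eps$ and $\eps'$ first differ in position $i$. Define $\lambda_\eps(\eta,s)=\psi(t(\eta-a_\eps s^k))$. This is a character because $k$ is additive. If $w$ is the prefix of $\eps$ of length $i-1$, define
\[\Theta_w=\{(\eta,s):|\eta-a_\eps s^k|\leq1,\ |s|\leq q^{hi}\}.\]

Suppose that $\eps'$ also extends $w$, and let $|s|\leq q^{hi}$. Then $|(a_\eps-a_{\eps'})s^k|\leq1$, so $\Theta_w$ is well defined. If $\eps_i=\eps_i'$, this bound improves to $1/|t|$, so the two characters agree on $\Theta_w$. If $\eps_i\neq\eps_i'$, their ratio at $s=\pi^{-hi}$ is $\psi(\pm tb)\neq1$. We have constructed a tree of characters.

When $E=0$, the average in (\ref{Average}) equals $\Gamma$. Adding $E$ changes the integrand only where $|\eta-a_\eps s^k|<q^c\sup|E|$. This proves (\ref{Average}).
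\end{proof}

To prove Theorem \ref{Fourier}, choose affine coordinates $(u,v)\in K\times K^{n-1}$ in which $\xi_0=0$ and $\nabla F(0)=(1,0)$. In a small ball, the zero set is a graph $u=g(v)$, where $g(0)=0$ and $\nabla g(0)=0$. The quotient $F/(u-g(v))$ takes values in $1+\pi^cR$ near $0$. Shrinking the ball does not increase the multiplier norm, so we may assume that $F=u-g(v)$.

In case (a), the function $g$ is additive near $0$. Thus $F(x-y)=F(x)-F(y)$ on a small ball. The conclusion follows from Lemmas \ref{OneVariable} and \ref{Pullback} and from (\ref{Schatten}).

In case (b), $g$ is not additive. Expand $g(v+se_i)=\sum_jg_{i,j}(v)s^j$. If $g_{i,j}$ were constant for all $i$ and all $j\geq1$, then $g$ would be additive. So we may assume that some $g_j=g_{1,j}$ with $j\geq1$ is non-constant. Let $k$ be the least such $j$, and put $a=g_k$.

Expanding $g(v+(s+s')e_1)$ in two ways shows that $\binom jig_j(v)$ is the coefficient of $s'^{\,j-i}$ in $g_i(v+s'e_1)$. This coefficient vanishes for $0<i<j\leq k$. Hence every $j$ with $1\leq j\leq k$ and $g_j\not\equiv0$ is additive. In particular $k$ is additive, and
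\begin{equation}\label{Taylor}
g(v+se_1)=g(v)+L(s)+a(v)s^k+O(|s|^{k+1})
\end{equation}
uniformly in $v$, where $L$ is an additive polynomial that does not depend on $v$.

We treat each residue class of $N$ modulo $k$ separately. Write $N=kJ+r$, where $r$ is fixed and is large enough for Lemma \ref{Slopes}. Apply that lemma with $D=\lfloor J/(4kh)\rfloor$, so that
\begin{equation}\label{Size}
|s|\leq q^{J/(4k)},\qquad|\eta|=O(q^{J/4})\qquad\text{on every }\Theta_\eps.
\end{equation}
Multiplying each subgroup by $R^{n-2}$ gives a tree of characters in $K^n$. The map
\[\Psi(\eta,s,\zeta)=\big(\pi^{kJ}\eta+L(\pi^Js),\ \pi^Js,\ \pi^{(k+1)J}\zeta\big)\]
is a bicontinuous additive automorphism of $K^n$. Let $\xi_\eps=(g(v_\eps),v_\eps)$. For large $J$ and $(\eta,s,\zeta)\in\Theta_\eps\times R^{n-2}$, the point $\xi_\eps+\Psi(\eta,s,\zeta)$ lies in $B$. By (\ref{Taylor}) and (\ref{Size}),
\[\pi^{-kJ}F(\xi_\eps+\Psi(\eta,s,\zeta))=\eta-a_\eps s^k+O(q^{-J/2}).\]
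By (\ref{Average}), the symbol $(\one_B\,\phi_N(F))\circ\Psi$ satisfies the hypothesis of Corollary \ref{Lower} at the points $\Psi^{-1}\xi_\eps$, with $\gamma=|\Gamma|/2$, once $J$ is large. Since $D$ is comparable to $N$, this proves (b).

\section{Results for Schur Multipliers}

We now prove Theorem \ref{Schur}. From \cite{PST25} we take the normal form below, and the idea of rescaling around many rows and a single column.

As in Section 5, we may take $(x_0,y_0)=0$, $x=(u,v)\in K\times K^{n-1}$ and $F=u-g(v,y)$. The map $y\mapsto g(0,y)$ is a submersion. We can therefore choose analytic coordinates $y=(w,z)\in K\times K^{n'-1}$ in which $g(0,w,z)=w$. By Lemma \ref{Pullback}, this does not affect Schur norms. Shrink the ball so that $\partial_wg\in1+\pi^cR$ throughout.

In case (a), $\phi_N(F)=\phi_N(u_0(f_1(x)-f_2(y)))$ near $0$ for some constant $u_0\neq0$. Lemmas \ref{OneVariable} and \ref{Pullback} give the bound.

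In case (b), $g$ depends on $z$. Otherwise we could solve $u=g(v,w)$ for $w$, and we would be in case (a). Say that $g$ depends on $z_1$. Let $k$ be the largest additive integer such that $g$ is a series in $z_1^k$, and let $g_*$ be its derivative with respect to $z_1^k$. Then $g_*$ is a nonzero series, and $g_*(0,y)=0$. Choose $y^0$ near $0$ with $g_*(\cdot,y^0)\not\equiv0$, and put
\[W(v)=\partial_wg(v,y^0),\qquad a(v)=-g_*(v,y^0)/W(v).\]
Then $a$ is a non-constant power series on a small ball about $0$.

Write $N=kJ+r$ and apply Lemma \ref{Slopes} with $D=\lfloor J/(4kh)\rfloor$, as before. Let $X$ and $\mathcal T$ be given by Lemma \ref{Kakeya}. Let $H\subset K^2$ be the subgroup generated by the $\Theta_\eps$. The bounds (\ref{Size}) hold on $H$.

To $\theta=(\eta,s)\in H$ and $\zeta\in R^{n'-2}$, we associate the column
\[y=y^0+\big(\pi^{kJ}\eta,\ \pi^Js,\ \pi^{(k+1)J}\zeta\big).\]
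To $T\in\mathcal T$, $\theta'=(\eta',s')\in H$ and $\zeta'\in R^{n-1}$, we associate the row $x=(u,v)$ given by
\[u=g(v_\eps,y^0)+\pi^{kJ}W(v_\eps)(\eta'-a_\eps s'^k),\qquad v=v_\eps+\pi^{(k+1)J}\zeta',\]
where $\eps=\eps(T)$. For large $J$ these maps take values in our balls, and they satisfy the hypothesis of Lemma \ref{Pullback}. It therefore suffices to bound from below the Schur norm of the pullback $\widetilde m$ of $\phi_N(F)$.

Expand $g$ to first order at $(v_\eps,y^0)$, treating $z_1^k$ as a variable. Since $k$ is additive, (\ref{Size}) gives
\[\pi^{-kJ}F(x,y)=W(v_\eps)\Big((\eta'-\eta)-a_\eps(s'-s)^k+O(q^{-J/2})\Big).\]
The factor $W(v_\eps)$ does not affect $\phi_r$. Consider the kernels $A=\widehat{\one_T}(\theta'-\theta)$ and $A'=\widehat{\one_{T'}}(\theta'-\theta)$, which do not depend on $\zeta$ or $\zeta'$. Integrating first in $\theta'$ and using (\ref{Product}) and (\ref{Average}), we get
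\[\iint\widetilde m\,A\,\overline{A'}=|H||X|\big(\Gamma+O(q^{-J/2})\big).\]
On the other hand, (\ref{Schatten}) and (\ref{Gain}) give
\[\norm{A}_{S_p}\norm{A'}_{S_{p'}}\leq|H||X|(4/D)^{1/2-1/p}.\]
Hence $\norm{\widetilde m}_{MS_p}\geq\frac12|\Gamma|(D/4)^{1/2-1/p}$ for large $N$, which proves (b).

\section{Examples}

Throughout this section, $1<p<\infty$ and $p\neq2$. We begin with the direct counterpart of Fefferman's theorem.

\begin{myex}
Let $Q$ be a nondegenerate quadratic form on $K^n$, where $n\geq2$ and $K$ does not have characteristic $2$. If $Q$ takes the value $1$ and $\chi$ is a nontrivial unitary character, then $\chi(1-Q)$ is not an $L^p$ multiplier. The partial Fourier integrals over the sets $\{|Q|\leq q^N\}$ converge in $L^p$ for every $f\in L^p$ if and only if $Q$ is anisotropic or $n=2$.
\end{myex}
\begin{proof}
Suppose that the level set of $Q$ through $\xi_0\neq0$ is locally a coset $\xi_0+H$. For $h\in H$ we have $Q(\xi_0\pm h)=Q(\xi_0)$, so $Q(h)=0$ and $h$ is orthogonal to $\xi_0$. The level set then fills an open part of its tangent hyperplane, so $Q$ vanishes on $\xi_0^\perp$. This forces $\xi_0^\perp\subset K\xi_0$, and hence $n=2$ and $Q(\xi_0)=0$. The first assertion now follows from Theorem \ref{Fourier}(b).

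By dilation, the multiplier norm of $\{|Q|\leq q^N\}$ depends only on the parity of $N\in\mathbb Z$. If $Q$ is isotropic and $n\geq3$, Theorem \ref{Fourier}(b) shows that both norms are infinite. If $Q$ is anisotropic, the sets are compact and open. If $Q$ is isotropic and $n=2$, then $Q$ is a product of linear forms and Lemma \ref{Polyhedral} applies. In these two cases the operators are uniformly bounded, and convergence follows by density.
\end{proof}

The next example shows that Theorem \ref{Main} detects curvature that is not visible in any zero set or boundary.

\begin{myex}
Let $K$ have characteristic zero. The polynomial $P=(2y_2-y_1^2)^2-\pi$ has no zeros in $K^2$, but $|P|^{it}$ is not an $L^p$ multiplier if $t$ is real and $q^{it}\neq1$. For an integer $j\geq0$, the set $\{y\in R^2:|y_2-y_1^2|\leq|y_1|^j\}$ is a multiplier if and only if $j\leq2$.
\end{myex}
\begin{proof}
The first symbol is non-constant and is invariant under the flow of $Y_2$, so Lemma \ref{Flow} applies. For $j\leq2$, the set equals $\{y\in R^2:|y_2|\leq|y_1|^j\}$, which is polyhedral. For $j\geq3$, any $N\geq1$ and small $s\neq0$, the point $(s,s^2)$ is interior to the set, while $(s,s^2(1+\pi^N))$ is interior to its complement. So the conclusion of Lemma \ref{Boxes} fails.
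\end{proof}

In positive characteristic, Theorem \ref{Fourier} separates curves that have the same tangent directions.

\begin{myex}
Let $K$ have characteristic $\ell>0$ and let $\chi$ be a nontrivial unitary character. The curves $u=v^\ell$ and $u=v^{\ell(\ell+1)}$ have only horizontal tangents. Near the origin, $\chi(u-v^\ell)$ is an $L^p$ multiplier, and $\chi(u-v^{\ell(\ell+1)})$ is not.
\end{myex}

The first of these symbols is not polyhedral, so the restriction on the characteristic in Theorem \ref{Main} is necessary.

Theorem \ref{Schur} applies to balls in groups of higher rank. Here $\norm{g}$ is the largest absolute value of an entry of the matrix $g$.

\begin{myex}
Let $n\geq3$. On $SL_n(K)\times SL_n(K)$, the indicator function of $\{\norm{xy^{-1}}\leq q^N\}$ has Schur norm at least a positive constant times $N^{|1/2-1/p|}$ for large $N$.
\end{myex}
\begin{proof}
Let $j=\lfloor N/(n-2)\rfloor$ and $\Delta=\operatorname{diag}(\pi^{-(n-1)j},\pi^j,\ldots,\pi^j)$. For $g\in SL_n(R)$, we have $\norm{\Delta g\Delta}\leq q^N$ exactly when $|g_{11}|\leq q^{-N'}$, where $N'=2(n-1)j-N$. For large $N$ we have $N'\geq N$.

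Let $\kappa\in SL_n(R)$ be a signed permutation matrix that exchanges the first two coordinates. Pulling back by $x\mapsto\Delta\kappa x$ and $y\mapsto\Delta^{-1}y$ gives the symbol $\one_R(\pi^{-N'}F)$ on $SL_n(R)\times SL_n(R)$, where $F(x,y)=(xy^{-1})_{21}$. Both partial gradients of $F$ are nonzero at $(I,I)$.

For small $s\neq0$, let $\alpha=I+sE_{23}$ and $\beta=I-sE_{31}$, where the $E_{ij}$ are matrix units. Then $F$ vanishes at $(\alpha,I)$, $(\beta,I)$ and $(\beta,\beta)$, but $F(\alpha,\beta)=s^2$. So the zero set is not of the form $\{f_1(x)=f_2(y)\}$ near $(I,I)$, and Theorem \ref{Schur}(b) applies.
\end{proof}

Our last example shows that the exponent in Theorem \ref{Fourier}(b) is sharp. Its proof is the argument of \cite{F73,C77}; see also \cite{J24} for the non-archimedean square function estimate.

\begin{myex}\label{Sharp}
Let $q$ be odd and $4/3\leq p\leq4$. For $N\geq1$, the indicator function of $\{(u,v)\in R^2:|u-v^2|\leq q^{-N}\}$ has multiplier norm at most $(N+2)^{|1/2-1/p|}$.
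\end{myex}
\begin{proof}
By interpolation and duality, we may take $p=4$. Let $M=\lceil N/2\rceil$, and split $R$ into balls $I$ of radius $q^{-M}$ with centers $v_I$. The part of the set lying over $I$ is a coset of
\[H_I=\{(u,v):|v|\leq q^{-M},\ |u-2v_Iv|\leq q^{-N}\}.\]
Let $S_I$ be the Fourier projection onto this coset. If $v_1+v_2=v_3+v_4$, then $v_1^2+v_2^2-v_3^2-v_4^2=2(v_1-v_3)(v_1-v_4)$. So only terms with $\{I_1,I_2\}=\{I_3,I_4\}$ survive when we expand the fourth power, and
\[\Big\|\sum S_If\Big\|_4^4\leq2\Big\|\sum|S_If|^2\Big\|_2^2.\]

Let $f_I$ be the Fourier projection of $f$ onto $K\times I$, and let $E_I$ be the averaging operator with symbol $\one_{H_I}$. Then $|S_If|^2\leq E_I|f_I|^2$. Divide the strip $|v|\leq q^{-M}$ into the region $|v|\leq q^{-N}$ and $N-M$ regions on which $|v|$ is constant. Within each region, any two of the $H_I$ either coincide or are disjoint. Plancherel's theorem and the positivity of the $|f_I|^2$ give
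\[\Big\|\sum E_I|f_I|^2\Big\|_2^2\leq(N-M+1)\Big\|\sum|f_I|^2\Big\|_2^2.\]
By Bessel's inequality, $\sum|f_I|^2$ is at most the average of $|f|^2$ over a ball of radius $q^M$ in the second variable. Therefore $\norm{\sum S_If}_4^4\leq(N+2)\norm{f}_4^4$.
\end{proof}

\end{document}
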